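\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Polynomial bounds for the complexity of polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the word complexity and the number of generalized diagonals of
the billiard in an arbitrary polygon grow at most polynomially. No condition
is imposed on the angles. We also show that the complexity of every polygon is
at least cubic on average, and is at least of order $n^{2.618}$ for all $n$.
\end{abstract}
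\maketitle

\section{Introduction}

Let $Q\subset\R^2$ be a polygon, by which we mean a region bounded by a simple
closed curve made of $k$ segments. An orbit of the billiard in $Q$ is a broken
line which runs through the interior of $Q$, is reflected in the sides as a
ray of light would be, and stops if it meets a vertex.

How many essentially different orbits of a given length are there? Two
counting functions make this question precise. A generalized diagonal is an
oriented orbit going from a vertex to a vertex. Let $N_g(t)$ count those of
length at most $t$, and $N_c(n)$ those with at most $n$ links. The sides of $Q$
are excluded, and by convention the $k$ vertices are included in $N_c$ as
diagonals with no link. The complexity $p(n)$ is the number of sequences of $n$
sides which some orbit hits in succession. Cassaigne, Hubert and Troubetzkoy
\cite{CHT} proved for convex polygons that
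\begin{equation}\label{cht}
p(n)=\sum_{j=0}^{n-1}N_c(j).
\end{equation}
The formula remains true without convexity, see \cite{Be}, \cite[\S1]{KNT} and
\cite[\S3.1]{AHT}. If $Q$ is rational, i.e.\ its angles lie in $\pi\mathbb Q$,
then $N_c(n)$ is of order $n^2$ by theorems of Masur \cite{M1,M2}, and so
$p(n)$ is of order $n^3$. For regular polygons exact asymptotics are given in
\cite{AHT}.

Much less is known about irrational polygons, and Katok placed the question
among his five most resistant problems in dynamics \cite{K2}. The only upper
bound valid for all polygons is his theorem that $N_c(n)$ and $p(n)$ grow
subexponentially \cite{K1}. Scheglov \cite{S1,S2} improved this to
$O(\exp(n^\e))$ for almost every triangle. The best general lower bound is
Troubetzkoy's $p(n)\ge cn^2$ \cite{Tr}. There are better ones in special cases:
Hooper \cite{Ho} found open sets of polygons in which $N_g(t)$ exceeds
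$t$ times a given power of $\log t$, and Scheglov \cite{S3} showed that for
almost every right triangle $N_c(n)\ge n^{2/\sqrt3-\e}$ infinitely often.
Krueger, Nogueira and Troubetzkoy \cite{KNT} proved that for a dense $G_\delta$
set of polygons $p(n)=n^{3+o(1)}$ along a subsequence.

It is conjectured that $p(n)$ always has a polynomial upper bound and a cubic
lower bound. We refer to the survey \cite{Gu} for this conjecture and to
\cite{MT} for background.

Our main theorem gives a polynomial upper bound for every polygon. Let $d$ be
the dimension of the $\mathbb Q$-vector space spanned by the angles of $Q$ in
$\R/\pi\mathbb Q$. Thus $d\le k-1$, and $d=0$ exactly when $Q$ is rational.

\begin{theorem}\label{upper}
For any polygon $Q$ there is a constant $C$ such that for all $n\ge1$
$$N_c(n)\le C\,n^{4+4\sqrt d}\qquad\text{and}\qquad p(n)\le C\,n^{5+4\sqrt d}.$$
\end{theorem}

A triangle has $d\le2$, and a right or isosceles triangle has $d\le1$. Hence

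\begin{corollary}
In every triangle $p(n)=O(n^{11})$. In every right or isosceles triangle
$p(n)=O(n^9)$.
\end{corollary}

Next we improve the lower bound.

\begin{theorem}\label{lower}
For any polygon $Q$ there is a constant $c>0$ such that for all $n\ge2$
$$\frac1n\sum_{j=1}^n\frac{p(j)}{j^3}\ge c
\qquad\text{and}\qquad
p(n)\ge c\,\frac{n^{(3+\sqrt5)/2}}{(\log n)^2}.$$
In particular $\limsup p(n)/n^3>0$ and $\limsup N_c(n)/n^2>0$.
\end{theorem}

The proof of Theorem \ref{upper} has two steps. The second step closes up a
piece of the unfolding of $Q$ into a compact translation surface, whose genus
is polynomial in $n$. The first step counts saddle connections on such a
surface with constants that are polynomial in the genus. Put
$\kappa_q:=\int_{-\pi/2}^{\pi/2}\cos^q\alpha\,d\alpha$.

\begin{theorem}\label{surface}
Let $X$ be a compact translation surface with marked points. Let $\Theta$ be
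the sum of the cone angles at these points and $\delta$ the length of the
shortest saddle connection. Then for every $q>0$
$$\sum_\gamma\Big(\frac{\delta}{|\gamma|}\Big)^{q+4}\le
\Big(\frac{\Theta}{\kappa_q}\Big)^{1+4/q},$$
where $\gamma$ runs over all oriented saddle connections of $X$.
\end{theorem}

For example, in genus $g$ with $m$ marked points there are at most
$64(2g-2+m)^3(L/\delta)^6$ saddle connections of length at most $L$. Masur's
bound has the better exponent $2$, but the constants in its effective version,
due to Vorobets \cite{V}, grow faster than exponentially with the genus.

{\bf Remark:} the idea of counting saddle connections through circle averages
of a function on the Teichm\"uller disc is that of Eskin and Masur \cite{EM}.
They use a system of inequalities whose length grows with the genus. We use
instead a single differential inequality, Theorem \ref{ineq}, in which the
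genus does not appear, and which also gives Theorem \ref{lower}. For power
weights our function is built from the closed one-forms on the space of
triangles found by Luo \cite{L}, which generalize work of Rivin \cite{R}. The
Laplacian of a different geometric function on Teichm\"uller discs is computed
in \cite{EKZ}.

These results fall short of the expected ones in two ways. Katok conjectured
that $N_c(n)=O(n^{2+\e})$ for every $\e>0$ (see \cite{S2}), whereas our exponent
is larger and depends on $d$. And we obtain the cubic lower bound only on
average. Whether $\liminf p(n)/n^3>0$ for every polygon remains open.

\section{A differential inequality}

In this paper a translation surface $X$ is compact but need not be connected.
It comes with a finite set $\Sigma$ of marked points which contains the
singularities and meets every component. A saddle connection is an oriented
geodesic segment which meets $\Sigma$ exactly at its ends, and $N_X(L)$ is the
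number of those of length at most $L$. We write $A$ for the area of $X$, and
$\Theta$, $\delta$ are as in Theorem \ref{surface}.

Let $\U$ be the set of unit vectors based at points of $\Sigma$. It is a union
of circles of total length $\Theta$. For $u\in\U$ let $r(u)$ be the distance one
travels in the direction $u$ before reaching the boundary of the Voronoi cell
of the base point. Using polar coordinates in each cell we have
\begin{equation}\label{area}
r\ge\delta/2,\qquad \int_\U r(u)^2\,du=2A.
\end{equation}
The point at distance $r(u)$ in the direction $u$ is the center of an immersed
open disc of radius $r(u)$ which avoids $\Sigma$. A saddle connection $\gamma$
leaving the base point of $u$ at an angle $|\alpha|<\pi/2$ to $u$ begins with a
full chord of this disc. Thus
\begin{equation}\label{chord}
r(u)\le\frac{|\gamma|}{2\cos\alpha}.
\end{equation}
For a smooth function $w:(0,\infty)\to\R$ define
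$$\Phi_w(X):=\int_\U w(r(u))\,du,\qquad Dw(r):=r\,w'(r).$$

We recall the standard facts on Delaunay triangulations, see \cite{MS,BS}. A
triangulation by saddle connections with vertex set $\Sigma$ is Delaunay if for
each edge $e$ the two opposite angles satisfy $\beta+\beta'\le\pi$. Such
triangulations exist. They are obtained from a canonical decomposition of $X$
into polygons inscribed in circles, dual to the Voronoi decomposition, by
adding diagonals. Put $I_e:=[\beta'-\pi/2,\pi/2-\beta]$, which is a single point
if $e$ is one of these diagonals. From either end of $e$ the dual Voronoi edge
is seen along an arc of $\U$. This arc is parametrized by the signed angle
$\alpha\in I_e$ with $e$, and on it $r=|e|/(2\cos\alpha)$. These arcs tile $\U$.
Therefore, summing over unoriented edges,
$$\Phi_w=\sum_e\Phi_{w,e},\qquad
\Phi_{w,e}:=2\int_{I_e}w\Big(\frac{|e|}{2\cos\alpha}\Big)\,d\alpha.$$
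We write $\vt_e$ for the direction of $e$, and $A_T$, $R_T$ for the area and the
circumradius of a triangle $T$.

We regard $\Phi_w$ as the function $g\mapsto\Phi_w(gX)$ on the hyperbolic plane
$\HH=SO(2)\backslash SL(2,\R)$. At a point $g$, lengths and directions are
measured in $gX$. Let $S_\omega$ be the symmetric matrix with eigenvalue $1$ in
the direction $\omega$ and $-1$ in the perpendicular direction. We normalize
the metric so that the geodesics $t\mapsto e^{tS_\omega}g$ have unit speed, and
write $\partial_\omega$ for the derivative along them. Then
$(\partial_0,\partial_{\pi/4})$ is an orthonormal frame. If a vector has length
$\ell$ and direction $\vt$, then
\begin{equation}\label{vector}
\partial_\omega\log\ell=\cos2(\vt-\omega),\qquad
\partial_\omega\vt=-\sin2(\vt-\omega).
\end{equation}
It follows that $|\nabla\log\ell|=1$ and $\Delta\log\ell=2$. Let
$a_t:=\operatorname{diag}(e^t,e^{-t})$ and let $k_\theta$ be the rotation by
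$\theta$. The circle average of a function $F$ on $\HH$ is
$\overline F(t):=\frac1{2\pi}\int_0^{2\pi}F(a_tk_\theta)\,d\theta$. If $\nabla F$
is locally Lipschitz, then for almost every $t>0$
\begin{equation}\label{radial}
\overline{\Delta F}=\overline F''+2\coth(2t)\,\overline F',\qquad
|\overline F'|\le\overline{|\nabla F|}.
\end{equation}

In this section we show

\begin{theorem}\label{ineq}
Suppose that $w'(r)/r$ is nondecreasing. Then for any translation surface,
almost everywhere on $\HH$,
$$\Delta\Phi_w+4\,|\nabla\Phi_w|\le\Phi_{D^2w-2Dw}.$$
\end{theorem}

We first compute the derivatives of $\Phi_w$.

\begin{lemma}\label{deriv}
For any smooth $w$ the function $\Phi_w$ is $C^1$, its gradient is locally
Lipschitz, and
\begin{align}
\partial_\omega\Phi_w&=\sum_e\Phi_{Dw,e}\cos2(\vt_e-\omega),\label{grad}\\
\Delta\Phi_w&=\Phi_{D^2w+2Dw}-8\sum_TA_T\frac{w'(R_T)}{R_T}\quad\text{a.e.}
\label{lap}
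\end{align}
The sums are over the edges and triangles of a Delaunay triangulation of $gX$.
\end{lemma}

\begin{proof}
Consider a single triangle $T$. Let its sides, in counterclockwise order, have
lengths $\ell_i$, directions $\vt_i$ and opposite angles $\beta_i$, and put
$R:=R_T=\ell_i/(2\sin\beta_i)$. Define the signed integrals
$$f_i[w]:=2\int_0^{\pi/2-\beta_i}w\Big(\frac{\ell_i}{2\cos\alpha}\Big)d\alpha,
\qquad f[w]:=f_1[w]+f_2[w]+f_3[w].$$
Applying $g$ to $T$ makes these smooth functions on $\HH$, and
\begin{equation}\label{fi}
\nabla f_i[w]=f_i[Dw]\,\nabla\log\ell_i-2w(R)\,\nabla\beta_i.
\end{equation}
The sum of the $\beta_i$ is constant, thus
\begin{equation}\label{df}
\nabla f[w]=\sum_if_i[Dw]\,\nabla\log\ell_i.
\end{equation}
Taking the divergence and applying \eqref{fi} to $Dw$ gives
$$\Delta f[w]=f[D^2w+2Dw]-2Rw'(R)\sum_i\nabla\beta_i\cdot\nabla\log\ell_i.$$
Rotate $T$ so that $\vt_1=0$. Then $\vt_2=\pi-\beta_3$ and $\vt_3=\pi+\beta_2$.
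Since $\beta_1=\pi+\vt_2-\vt_3$, formula \eqref{vector} yields
$$\nabla\beta_1\cdot\nabla\log\ell_1=\partial_0\beta_1=\sin2\beta_2+\sin2\beta_3,$$
and likewise for the other indices. As $\sum_i\sin2\beta_i=2A_T/R^2$, we get
\begin{equation}\label{ddf}
\Delta f[w]=f[D^2w+2Dw]-8A_T\,w'(R)/R.
\end{equation}

For a triangulation $\T$ of $X$ let $\Phi_w^\T$ be the sum of $f[w]$ over its
triangles. This smooth function equals $\Phi_w$ on the closed set $\HH_\T$ where
$g\T$ is Delaunay. The sets $\HH_\T$ cover $\HH$. The cover is locally finite,
because the lengths of Delaunay edges are locally bounded. By \eqref{df}, on
$\HH_\T$ the derivative $\partial_\omega\Phi_w^\T$ is the right side of
\eqref{grad}. This does not depend on which Delaunay triangulation is used,
since the added diagonals contribute $0$. Hence $\Phi_w$ is $C^1$ and
\eqref{grad} holds. The gradient is continuous and locally agrees at each point
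with one of finitely many smooth fields, so it is locally Lipschitz. Finally
$\Delta\Phi_w=\Delta\Phi_w^\T$ almost everywhere on $\HH_\T$, and \eqref{ddf}
gives \eqref{lap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
We use the cotangent formula: for every triangle and every direction $\omega$,
\begin{equation}\label{cot}
2A_T=\sum_i\ell_i^2\cot\beta_i\,\sin^2(\vt_i-\omega).
\end{equation}
Indeed $\ell_i^2\cot\beta_i=2R_T^2\sin2\beta_i$, these three numbers add up to
$4A_T$, and the values of $\vt_i$ given above show that
$\sum_i\sin2\beta_i\cos2(\vt_i-\omega)=0$.

Put $h(r):=w'(r)/r$. For a Delaunay edge $e$ let
$$H_e(\alpha):=|e|^2\tan\alpha\;h(r),\qquad r=\frac{|e|}{2\cos\alpha}.$$
If $\beta$ is the angle opposite to $e$ in an adjacent triangle $T$, then
$H_e(\pi/2-\beta)=|e|^2\cot\beta\;h(R_T)$. Moreover $H_e$ is odd. Multiply
\eqref{cot} by $h(R_T)$, sum over $T$, and group the terms by edges. This gives
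$$2\sum_TA_T\,h(R_T)=\sum_e\sin^2(\vt_e-\omega)\int_{I_e}H_e'(\alpha)\,d\alpha.$$
Since $h$ is nondecreasing,
$$H_e'=4r^2h(r)+|e|^2\tan^2\alpha\;r\,h'(r)\ge4Dw(r).$$
The Delaunay condition says that $I_e$ is positively oriented, so
$\int_{I_e}H_e'\ge2\Phi_{Dw,e}$. Together with \eqref{grad} this yields
$$\sum_TA_T\,h(R_T)\ge\sum_e\Phi_{Dw,e}\sin^2(\vt_e-\omega)
=\tfrac12\big(\Phi_{Dw}-\partial_\omega\Phi_w\big).$$
By \eqref{lap} we conclude that
$\Delta\Phi_w\le\Phi_{D^2w-2Dw}+4\,\partial_\omega\Phi_w$ for every $\omega$.
It remains to choose $\omega$ with $\partial_\omega\Phi_w=-|\nabla\Phi_w|$.
\end{proof}

\section{Proof of Theorem \ref{upper}}

\subsection{Counting saddle connections}

\begin{proof}[Proof of Theorem \ref{surface}]
Take $w(r)=r^{-q}$ and write $\Phi:=\Phi_w$. Formula \eqref{grad} shows that
$x:=|\nabla\Phi|/(q\Phi)$ lies in $[0,1]$, and Theorem \ref{ineq} reads
$$\Delta\Phi\le q\,(q+2-4x)\,\Phi.$$
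Put $s:=q+4$ and $F:=\Phi^{s/q}$. Then almost everywhere
$$\frac{\Delta F}{F}=\frac sq\,\frac{\Delta\Phi}{\Phi}
+\frac sq\cdot\frac4q\,\frac{|\nabla\Phi|^2}{\Phi^2}
\le s\,(q+2-4x+4x^2)\le s(s-2).$$
For a unit vector $v$ the function $g\mapsto|gv|^{-s}$ is an eigenfunction of
$\Delta$ with this same eigenvalue $s(s-2)$. Its circle average $\Omega(t)$ does
not depend on $v$. By \eqref{radial} the function
$\sinh(2t)\,(\overline F'\Omega-\overline F\,\Omega')$ is nonincreasing, and it
tends to $0$ as $t\to0$. Hence $\overline F/\Omega$ is nonincreasing, and
\begin{equation}\label{super}
\overline F(t)\le F(\mathrm{id})\,\Omega(t)\qquad(t\ge0).
\end{equation}

Now take a finite set of saddle connections and split it into classes
$E_1,\dots,E_m$ according to their directions modulo $\pi$. Let $v_j$ be a unit
vector parallel to $E_j$. In $gX$, two members of $E_j$ which start at the same
point make an angle of at least $\pi$. The open arcs of length $\pi$ in $\U$
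centered at their initial vectors are therefore disjoint, and \eqref{chord}
gives
$$\Phi(g)\ge2^q\kappa_q\sum_{\gamma\in E_j}|\gamma|^{-q}\,|gv_j|^{-q}.$$
Here $|\gamma|$ is the length in $X$. Since $s/q\ge1$ it follows that
$$F(g)\ge c_j\,|gv_j|^{-s},\qquad
c_j:=(2^q\kappa_q)^{s/q}\sum_{\gamma\in E_j}|\gamma|^{-s}.$$

Let $J_j$ be the set of $\theta$ for which $k_\theta v_j$ makes an angle less
than $\e$ with the vertical axis. We fix $\e$ so small that these sets are
disjoint. Outside $J_j$ we have $|a_tk_\theta v_j|^{-s}=O(e^{-st})$. On the other
hand $\Omega(t)\ge\mathrm{const}\cdot e^{(s-2)t}$, as one sees from the angles
within $e^{-2t}$ of the vertical. Thus as $t\to\infty$
$$\overline F(t)\ge\sum_j\frac{c_j}{2\pi}\int_{J_j}|a_tk_\theta v_j|^{-s}d\theta
=(1-o(1))\,\Omega(t)\sum_jc_j.$$
Comparing with \eqref{super} and using $r\ge\delta/2$ we obtain
$$\sum_jc_j\le F(\mathrm{id})\le\big(\Theta\,(2/\delta)^q\big)^{s/q}.$$
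This is the claimed inequality for our finite set, which was arbitrary.
\end{proof}

\subsection{Closing up the unfolding}

Let $\rho_i\in O(2)$ be the linear part of the reflection in the $i$th side of
$Q$. Let $B_m$ be the set of products of at most $m$ of the $\rho_i$. In the
group which they generate, the rotations form a subgroup of index two. It is
generated by the rotations through twice the angles of $Q$, so it is a finitely
generated abelian group of rank $d$. Therefore
\begin{equation}\label{growth}
C^{-1}m^d\le\#B_m\le Cm^d\qquad(m\ge1).
\end{equation}

For each $g\in B_m$ take two polygons $Q_g^+:=gQ$ and $Q_g^-:=-gQ$, all
considered disjoint. If $g\rho_i\in B_m$, glue the $i$th side of $Q_g^\pm$ to the
$i$th side of $Q^\pm_{g\rho_i}$. Otherwise glue the $i$th side of $Q_g^+$ to the
$i$th side of $Q_g^-$. In both cases the two sides are parallel, have the same
length and have opposite outer normals, and we glue them by a translation. The
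result is a translation surface $X_m$, on which we mark all the vertices.

The gluings of the first kind are those of the usual unfolding. So if
$g\in B_{m-n}$, a billiard orbit with at most $n$ links unfolds to a geodesic of
$X_m$ starting in $Q_g^\pm$. Conversely, a geodesic which starts in the interior
of $Q_g^\pm$, or enters it from a corner, and crosses fewer than $n$ sides is
such an unfolded orbit.

\begin{lemma}\label{bounded}
The surface $X_m$ has $\Theta=2\pi(k-2)\,\#B_m$. There is a constant $K$,
depending only on $Q$, such that $A\le K\Theta$ and $\delta\ge1/K$, and such that
a geodesic segment of length $L$ without marked points in its interior crosses
at most $K(L+1)$ sides.
\end{lemma}

\begin{proof}
The statements on $\Theta$ and $A$ hold because there are $2\,\#B_m$ polygons.
Let $\eta>0$ be the least distance from a vertex of $Q$ to a side not
containing it. A saddle connection starts at a vertex of some polygon and must
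reach a side not containing this vertex, thus $\delta\ge\eta$.

Choose $\e<\eta/4$ so that two points on distinct sides of $Q$ at distance at
most $\e$ lie within $\eta/4$ of a vertex. A segment of length $\e$ which crosses
two sides then stays within $\eta/2$ of a marked point. In this neighborhood the
sides are radii, separated by angles of $Q$, and the segment subtends an angle
less than $\pi$. So it crosses a bounded number of sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The case $d=0$ follows from Masur's quadratic bound \cite{M2} and \eqref{cht},
so let $d\ge1$. For each $g\in B_n$, a generalized diagonal with between $1$ and
$n$ links unfolds to a saddle connection of $X_{2n}$ which starts in $Q_g^+$ and
has length at most $n\operatorname{diam}Q$. Different choices of $g$ or of the
diagonal give different saddle connections. By Theorem \ref{surface} and Lemma
\ref{bounded},
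$$(N_c(n)-k)\,\#B_n\le N_{X_{2n}}(n\operatorname{diam}Q)
\le C_q\,n^{q+4}\,(\#B_{2n})^{1+4/q}.$$
With \eqref{growth} this gives $N_c(n)=O(n^{4+q+4d/q})$. Take $q=2\sqrt d$. The
bound on $p(n)$ follows from \eqref{cht}.
\end{proof}

\section{Proof of Theorem \ref{lower}}

Again we first treat translation surfaces, uniformly in the genus. Let
$\phi:=(1+\sqrt5)/2$.

\begin{proposition}\label{low}
For every $K$ there are $c>0$ and $L_0$ with the following property. If a
translation surface satisfies $A\le K\Theta$ and $\delta\ge1/K$, then for all
$L\ge L_0$
$$\sum_{|\gamma|\le L}\frac1{|\gamma|}\ge c\,\Theta L
\qquad\text{and}\qquad
N_X(L)\ge c\,\Theta\,\frac{L^\phi}{(\log L)^2}.$$
\end{proposition}

The two inequalities are proved in the next two subsections, where all
constants depend only on $K$.

\subsection{The bound on average}

This is the pigeonhole argument familiar from the rational case, compare
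\cite{M1,V}. Put $r_0:=2\sqrt K$. By \eqref{area}, on each surface $a_tk_\theta X$
the set $\{r\le r_0\}\subset\U$ has measure at least $\Theta/2$. The two arcs
belonging to a Delaunay edge $e$ have total length at most $2\pi$, and on them
$r\ge|e|/2$. So this surface has at least $\Theta/(4\pi)$ saddle connections of
length at most $2r_0$.

Write $L=2r_0e^t$ with $t\ge0$, and let $\gamma$ be a saddle connection of $X$
with direction $\vt$. If $|a_tk_\theta\gamma|\le2r_0$, then $|\gamma|\le L$ and
$|\cos(\vt+\theta)|\le4r_0^2/(L|\gamma|)$. The proportion of $\theta$ satisfying the
last inequality is at most its right side. Averaging over $\theta$ we get
$$\frac{\Theta}{4\pi}\le\frac{4r_0^2}{L}\sum_{|\gamma|\le L}\frac1{|\gamma|}.$$

\subsection{The bound for every length}

Fix a smooth concave function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ and
$\psi=1$ on $[1,\infty)$. For $\sigma\in\R$ let
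$w=w_\sigma(r):=\psi(e^{-2\sigma}r^2)$. Then $0\le Dw\le2w\le2$, and $Dw(r)=0$ for
$r\ge e^\sigma$. Define
$$U(t,\sigma):=\frac1\Theta\,\overline{\Phi_{w_\sigma}}(t).$$
The proof of Lemma \ref{deriv}, with $\sigma$ as an extra parameter, shows that
$U$ is $C^1$ with locally Lipschitz derivatives. Since $\partial_\sigma w=-Dw$,
\begin{equation}\label{Us}
\Theta\,U_\sigma=-\overline{\Phi_{Dw}},\qquad
\Theta\,U_{\sigma\sigma}=\overline{\Phi_{D^2w}},\qquad
|U_t|\le-U_\sigma\le2U,
\end{equation}
where the bound on $U_t$ comes from \eqref{grad}. We will bound $U$ from above
in terms of $N_X$, and from below by means of Theorem \ref{ineq}.

\begin{lemma}\label{Uup}
If $t\ge0$ and $L\ge2e^{t+\sigma}$, then
$$U(t,\sigma)\le C\Big(e^{-2t}\,\frac{N_X(L)}{\Theta}+\frac{e^{t-\sigma}}{L}\Big).$$
\end{lemma}

\begin{proof}
By \eqref{grad} and \eqref{Us}, the quantity $-\Theta\,(U_t+U_\sigma)$ is the mean
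over $\theta$ of $2\sum_e\Phi_{Dw,e}\sin^2\vt_e$, computed in $a_tk_\theta X$. We
have $0\le\Phi_{Dw,e}\le4\pi$. This term vanishes unless $e$ has length at most
$2e^\sigma$ in $a_tk_\theta X$, and hence at most $2e^{t+\sigma}$ in $X$. For a fixed
saddle connection the mean of $\sin^2\vt_e$ equals $1/(1+e^{2t})$. Thus
$$-(U_t+U_\sigma)\le8\pi e^{-2t}\,N_X(2e^{t+\sigma})/\Theta.$$
Define $\tau\ge0$ by $L=2e^{t+\sigma+2\tau}$ and integrate along the segment from
$(t,\sigma)$ to $(t+\tau,\sigma+\tau)$. We get
$$U(t,\sigma)\le4\pi e^{-2t}\,N_X(L)/\Theta+U(t+\tau,\sigma+\tau).$$
By \eqref{area} the last term is at most
$2K\psi'(0)\,e^{-2\sigma-2\tau}=4K\psi'(0)\,e^{t-\sigma}/L$.
\end{proof}

\begin{lemma}\label{Ulow}
Let $x,y\ge0$, and put $t=1+(x+y)/2$ and $\sigma=(x-y)/2$. Then
$$U(t,\sigma)\ge c\,(1+xy)^{-1/4}\exp\big(-(\sqrt{2x}-\sqrt y\,)^2\big).$$
\end{lemma}

\begin{proof}
Since $\psi$ is concave, Theorem \ref{ineq} applies to $-w_\sigma$. Averaging over
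circles and using \eqref{radial} and \eqref{Us}, we have almost everywhere
$$U_{tt}+2\coth(2t)\,U_t-4|U_t|\ge U_{\sigma\sigma}+2U_\sigma.$$
For $t\ge1$ we have $1\le\coth(2t)\le2$, so the left side is at most
$U_{tt}+6U_t$, whatever the sign of $U_t$. Put $G(x,y):=e^{2x+y}\,U$. Since
$\partial_x=(\partial_t+\partial_\sigma)/2$ and
$\partial_y=(\partial_t-\partial_\sigma)/2$, we find
$$G_{xy}-2G=\tfrac14\,e^{2x+y}\big(U_{tt}+6U_t-U_{\sigma\sigma}-2U_\sigma\big)\ge0.$$
The inequalities in \eqref{Us} give $G_x\ge0$ and $G_y\ge0$. Integrating over a
rectangle therefore yields
$$G(x,y)\ge G(0,0)+2\int_0^x\!\!\int_0^yG.$$
Iterating this inequality we obtain
$$\frac{G(x,y)}{G(0,0)}\ge\sum_{j\ge0}\frac{(2xy)^j}{(j!)^2}
=\frac1\pi\int_0^\pi e^{2\sqrt{2xy}\,\cos\alpha}\,d\alpha
\ge\frac{c\,e^{2\sqrt{2xy}}}{(1+xy)^{1/4}}.$$
Finally $G(0,0)=U(1,0)$ is bounded below, because $r\ge1/(2eK)$ on each of the
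surfaces $a_1k_\theta X$.
\end{proof}

To combine the two lemmas, take $y\ge1$ and $x:=(3-\sqrt5)\,y$. Then
$\sqrt{2x}-\sqrt y=(\sqrt5-2)\sqrt y$, and Lemma \ref{Ulow} gives
$$U(t,\sigma)\ge c\,y^{-1/2}e^{-(9-4\sqrt5)y}.$$
Let
$$L:=C_1\,y^{1/2}e^{(10-4\sqrt5)y}.$$
Note that $t+\sigma=1+x$ and $t-\sigma=1+y$. If the constant $C_1\ge1$ is large
enough, then $L\ge2e^{t+\sigma}$ and the second term in Lemma \ref{Uup} is at most
half of our lower bound for $U$. Since $2t=2+x+y$, we conclude that
$$N_X(L)\ge c\,\Theta\,y^{-1/2}e^{(3\sqrt5-5)y}.$$
Now $3\sqrt5-5=\phi\,(10-4\sqrt5)$, so the right side is a constant multiple of
$\Theta L^\phi y^{-(1+\phi)/2}$. Moreover $1\le y\le\log L$, and every large $L$
arises from some $y$. This completes the proof of Proposition \ref{low}.

\subsection{Return to the polygon}

By Lemma \ref{bounded}, Proposition \ref{low} applies to all the surfaces $X_m$
with the same constants. Fix $L\ge L_0$ and an integer $M>K(L+1)$. We sort the
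saddle connections of $X_m$ of length at most $L$ into three classes.

Those which are sides of the polygons number at most $2k\,\#B_m$. Any other one
starts into a definite polygon $Q_g^\pm$ and crosses fewer than $M$ sides. If
$g\in B_{m-M}$, it is the unfolding of a generalized diagonal of the same length,
and each diagonal occurs at most $2\,\#B_m$ times in this way. Those which remain
number at most $C(L)\,(\#B_m-\#B_{m-M})$, since a saddle connection is determined
by its initial corner, the sides it crosses and its final corner. By
\eqref{growth} there is a sequence of $m$ tending to infinity along which
$\#B_{m-M}/\#B_m\to1$. Divide the inequalities of Proposition \ref{low} by
$2\,\#B_m$ and pass to the limit along this sequence. For all $L\ge L_0$ we obtain
\begin{equation}\label{poly}
\sum_{|\gamma|\le L}\frac1{|\gamma|}\ge cL-kK,\qquad
N_g(L)\ge c\,\frac{L^\phi}{(\log L)^2}-k,
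\end{equation}
where $\gamma$ now runs over the generalized diagonals of $Q$.

By Lemma \ref{bounded} a generalized diagonal of length $t$ has at most
$K(t+1)+1$ links. Hence \eqref{cht} gives a constant $b>0$ such that for all
large $n$
\begin{equation}\label{pN}
p(n)\ge\frac n2\,N_c(\lfloor n/2\rfloor)\ge\frac n2\,N_g(bn).
\end{equation}
The second inequality of Theorem \ref{lower} follows for large $n$ from
\eqref{poly} and \eqref{pN}, because $1+\phi=(3+\sqrt5)/2$.

For the first one, note that $1/|\gamma|\le2\int_{|\gamma|}^{2L}t^{-2}\,dt$ when
$|\gamma|\le L$. So \eqref{poly} implies that for large $n$
$$\int_0^{bn}\frac{N_g(t)}{t^2}\,dt\ge c\,n.$$
By \eqref{pN}, for large $j$ the integral over $[b(j-1),bj]$ is at most
$C\,p(j)/j^3$. Summing over $j\le n$ gives the first inequality for large $n$.
Decreasing $c$ takes care of the remaining values of $n$ in both inequalities.
The last assertion of the theorem follows from the first inequality and from
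$p(n)\le nN_c(n)$. \qed

\end{document}
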